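\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rudin's $\Lambda(p)$ conjecture in arithmetic progressions]{On Rudin's $\Lambda(p)$ conjecture\\ for the squares in an arithmetic progression}
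\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11B25, 11G30, 43A46; Secondary: 11B30, 11N36}
\keywords{Arithmetic progressions, squares, $\Lambda(p)$ sets, additive energy, square sieve, Kodaira--Parshin families}

\begin{abstract}
Let $\cS_N(q,a)$ be the set of $n\in\{0,\dots,N-1\}$ for which $qn+a$ is a square. We prove that every trigonometric polynomial $f$ with frequencies in $\cS_N(q,a)$ satisfies $\|f\|_4\le C_\eps N^{\eps}\|f\|_2$, uniformly in $q\neq0$ and $a$. Thus Rudin's $\Lambda(p)$ conjecture holds, up to a factor $N^\eps$, inside every arithmetic progression of length $N$. If the progression contains at least $N^\eps$ squares, the loss is only a power of $\log N$. The same results hold for $k$-th powers. In particular, the conjectures of Chang and Ruzsa on the additive energy and the sumset of a set of squares are true for all sets of polynomial density in an arithmetic progression.
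\end{abstract}

\maketitle

\section{Introduction}

It is classical that a positive integer $m$ is a sum of two squares in $O(m^\eps)$ ways. Hence the $L^4$ and $L^2$ norms of a trigonometric polynomial whose frequencies are squares below $N$ differ by a factor $O(N^\eps)$. One may ask whether the same is true for the squares among $N$ consecutive terms of any non-constant arithmetic progression. The divisor bound says nothing here, because the terms may be arbitrarily large compared with $N$.

Given integers $q\ne0$, $a$ and $k\ge 2$, put
$$
\cS^{k}_N(q,a)=\{n\in\bZ\ |\ 0\le n<N \text{ and } qn+a \text{ is a $k$-th power}\}.
$$
For $k=2$ we omit the exponent, as in Gonz\'alez-Jim\'enez and Xarles \cite{GJX}, and we write $Q(N)$ for the maximum of $\#\cS_N(q,a)$. For a finite set $A\subset\bZ$, let $\kappa(A)$ be the least constant such that
$$
\int_0^1\Big|\sum_{n\in A}c_ne(n\theta)\Big|^4d\theta\le\kappa(A)\Big(\sum_{n\in A}|c_n|^2\Big)^2
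$$
for all complex numbers $c_n$, where $e(\theta)=e^{2\pi i\theta}$. The additive energy $E(A)$ is the number of solutions of $n_1+n_2=n_3+n_4$ in $A$. The Cauchy--Schwarz inequality and the choice $c_n=1$ give
\begin{equation}\label{energy}
(\#A)^4\le E(A)\,\#(A+A),\qquad E(A)\le\kappa(A)\,(\#A)^2 .
\end{equation}

Rudin \cite{Rudin} conjectured that $Q(N)=O(\sqrt N)$. He was led to this by a problem in harmonic analysis, now known as his $\Lambda(p)$ conjecture: for $p<4$, one should have $\|f\|_p\le C_p\|f\|_2$ whenever the frequencies of $f$ are squares. This would give $\kappa(X)\ll_\eps(\#X)^\eps$ for every finite set $X$ of squares. By \eqref{energy} it would then give Chang's conjecture $E(X)\ll_\eps(\#X)^{2+\eps}$ and Ruzsa's conjecture $\#(X+X)\gg_\eps(\#X)^{2-\eps}$; see \cite{Chang} and the survey of Cilleruelo and Granville \cite{CG}.

On the counting side, Szemer\'edi \cite{Szemeredi} showed that $Q(N)=o(N)$. Bombieri, Granville and Pintz \cite{BGP} reached $N^{2/3+o(1)}$, and Bombieri and Zannier \cite{BZ} reached $N^{3/5+o(1)}$. The exact value of $Q(N)$ for $N\le52$ was found in \cite{GJX}. Bourgain and Demeter \cite{BD} obtained the expected bound when $q$ has boundedly many divisors, and Kravatskiy \cite{Kravatskiy} deduced it in general from the $abc$ conjecture. A bound for the number of squares, however, says little about how they are placed: from $Q(N)=O(\sqrt N)$ one gets directly only $\kappa(\cS_N(q,a))=O(\sqrt N)$.

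On the analytic side, Demeter \cite{Demeter} recently proved that $\kappa(\{1,4,\dots,H^2\})\asymp\log H$; see also \cite{L4}. This gives
\begin{equation}\label{height-bound}
\kappa(\cS_N(q,a))\ll\log(|a|+|q|N),
\end{equation}
which is not uniform in the progression.

Our main result removes the dependence on $q$ and $a$.

\begin{thm}\label{main}
Let $k\ge2$ and $\eps>0$. There is a constant $C=C(k,\eps)$ such that, for all integers $N\ge3$, $q\neq0$ and $a$, the set $\cS=\cS^k_N(q,a)$ has the following properties.
\begin{itemize}
\item[(U)] $\kappa(\cS)\le CN^{\eps}$.
\item[(D)] If $\#\cS\ge N^{\eps}$, then $\kappa(\cS)\le C(\log N)^{C}$.
\item[(R)] If the Riemann hypothesis holds for Dedekind zeta functions, then $\kappa(\cS)\ll_k(\log N)^3$, whatever the size of $\cS$.
\end{itemize}
\end{thm}

Statements (U) and (D) are unconditional. Some power of $\log N$ is necessary for squares, as the progression $(q,a)=(1,0)$ shows. From (D) we deduce the conjectures of Chang and Ruzsa, with a logarithmic loss only, for every set of squares or $k$-th powers of polynomial density in an arithmetic progression (Corollary \ref{chang}). From (U) we deduce that any set of positions $B\subset\{0,\dots,N-1\}$ carries at most $N^{o(1)}\#(B+B)^{1/2}$ squares of any progression (Corollary \ref{patterns}). We do not prove the $\Lambda(p)$ conjecture itself, since our bounds depend on $N$.

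A bound for the height of $a/q$ of the kind predicted by Vojta's conjectures would reduce the case of squares to \eqref{height-bound}. Effective forms of the $abc$ and Vojta conjectures have very recently been announced (they are quoted in \cite{Ten}). We make no use of them, and our argument does not bound $q$.

The proof has two parts. The first is a form of Heath-Brown's square sieve \cite{HB} for trigonometric polynomials. It gives the theorem if a positive proportion of the small primes do not divide $q$. No congruence argument can guarantee this, and the second part proves it by a global argument. Five powers in the progression give a rational point on one of the curves $C_I$ studied in \cite{BGP} and \cite{GJX}. Modulo a prime dividing $q$, this point reduces to a trivial point. We attach Galois representations to both points, and show that either $q$ is small or the primes dividing $q$ avoid a Chebotarev class in a number field of bounded degree. The discriminant of this field may be a large power of $N$, which is too large for the usual effective Chebotarev theorem. But there are many choices of five terms, and for a suitable one we can apply a theorem of Lemke Oliver and Smith \cite{LOS}.

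\section{Preliminaries: equivalences, curves and heights}\label{prelim}

The exponent $k\ge2$ is fixed, and all constants may depend on it. We assume $N\ge3$ and write $[N]=\{0,\dots,N-1\}$. We denote by $h$ the absolute logarithmic Weil height and by $\hF$ the stable Faltings height. The absolute value of the discriminant of a number field $L$ is $D_L$.

The constant $\kappa(A)$ increases with $A$, and it is unchanged when $A$ is translated or dilated. The bound $\|f\|_\infty^2\le\#A\,\|f\|_2^2$ and the triangle inequality give
\begin{equation}\label{trivial}
\kappa(A)\le\#A,\qquad \kappa(A\cup\{n\})^{1/4}\le\kappa(A)^{1/4}+1.
\end{equation}

Let $t\in\bQ$. We call a set $A\subset\bZ$ \emph{$t$-admissible} if the numbers $t+n$, for $n\in A$, are non-zero and lie in a single class of $\bQ^*/(\bQ^*)^k$. After the removal of at most one element, $\cS_N^k(q,a)$ is $(a/q)$-admissible.

A prime $p$ is \emph{good for $t$} if $p\equiv1\pmod k$ and $p$ does not divide the denominator of $t$. We write $\pi_t(x)$ for the number of primes in $(x/2,x]$ that are good for $t$.

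\begin{lemma}\label{sub}
Let $A\subset[N]$ be $t$-admissible, and let $0\le r<s$ be integers. Put
$$
A'=\{n\in\bZ\ |\ r+sn\in A\},\qquad t'=(t+r)/s .
$$
Then $A'$ is a $t'$-admissible subset of $[N]$, and every prime that is good for $t'$ is good for $t$.
\end{lemma}

\begin{proof}
We have $t'+n=(t+r+sn)/s$ and $t=st'-r$.
\end{proof}

Let $\cB\subset\bA^5$ be the open set of tuples $I=(n_0,\dots,n_4)$ with
$$
\Delta_I=\prod_{i<j}(n_j-n_i)\neq0 .
$$
For $I\in\cB$, consider the line in $\bP^4$ formed by the points $[u+vn_0:\dots:u+vn_4]$. Let $C_I$ be its inverse image under $[X_0:\dots:X_4]\mapsto[X_0^k:\dots:X_4^k]$. At most one coordinate vanishes at each point of the line. Hence $C_I$ is a smooth complete intersection, and in particular it is geometrically connected. The function
$$
\tau=u/v:C_I\longrightarrow\bP^1
$$
has degree $k^4$ and five branch points, each of index $k$. So the genus of $C_I$ is $g=1+k^3(3k-5)/2\ge5$. These curves are the fibres of a smooth projective family $\cC\to\cB$, on which $\tau$ is a morphism.

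The group scheme $\Upsilon=\mu_k^4$ acts on $\cC$ by scaling $X_1,\dots,X_4$, and it preserves $\tau$. The points of $C_I$ with $\tau=\infty$ are the \emph{trivial points}. They form the orbit of $T=[1:1:1:1:1]$.

If $\{n_0,\dots,n_4\}$ is $t$-admissible, choose $x_i\in\bQ$ with $x_i^k=(t+n_i)/(t+n_0)$. Then
\begin{equation}\label{point}
P=[1:x_1:x_2:x_3:x_4]\in C_I(\bQ),\qquad \tau(P)=t .
\end{equation}
If $p$ divides the denominator of $t$, then $x_i^k\equiv1\pmod p$ for all $i$. Therefore
\begin{equation}\label{reduction}
P\equiv\sigma T\pmod p\qquad\text{for some }\sigma\in\Upsilon(\bF_p).
\end{equation}

The following standard lemma will make our height estimates uniform in $I$.

\begin{lemma}\label{heights}
Let $V$ be a variety over $\Qbar$, not necessarily irreducible. Let $\phi$ and $\psi$ be morphisms from $V$ to projective spaces, and suppose that $\phi$ has finite fibres. Then $h(\psi(v))\ll 1+h(\phi(v))$ for all $v\in V(\Qbar)$, with a constant depending only on $V$, $\phi$ and $\psi$.
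\end{lemma}

\begin{proof}
By Noetherian induction, we may suppose that $V$ is irreducible and replace it by any non-empty open subset. So we may suppose that $\phi$ and $\psi$ take values in standard affine charts. Since $\phi$ has finite fibres, each coordinate of $\psi$ satisfies an algebraic equation whose coefficients are polynomials in the coordinates of $\phi$. After shrinking $V$, the leading coefficient vanishes nowhere. The height of a root of a polynomial exceeds the height of its vector of coefficients by at most $\log 2$, and the lemma follows.
\end{proof}

\section{The elementary case: many good primes}\label{sieve}

In this section we bound $\kappa(A)$ under the assumption that good primes are plentiful. We apply the square sieve to the Fourier coefficients of a function supported on a level set of $f$. The cross terms are then treated as in Gallagher's larger sieve \cite{Gallagher}: a small non-zero integer has few prime factors. The idea of combining Parseval's identity with majorants whose frequencies have polynomial size comes from the treatment of the first squares in \cite{L4}.

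\begin{prop}\label{fourth}
Let $A\subset[N]$ be $t$-admissible. Let $c>0$ and $y\ge4$, and suppose that $\pi_t(x)\ge cx/\log x$ for all $x\ge y$. Then
$$
\kappa(A)\ll_c y+(\log N)^3 .
$$
\end{prop}

\begin{proof}
Let $p$ be good for $t$, and let $\chi_p$ be a character of order $k$ modulo $p$. Since $A$ is $t$-admissible, there is a root of unity $\xi_p$ such that $\chi_p(t+n)=\xi_p$ for all $n\in A$ with $t+n\not\equiv0\pmod p$. For $m\in\bZ$, define
$$
\psi_p(m)=
\begin{cases}
\overline{\xi_p}\,\chi_p(t+m)&\text{if }t+m\not\equiv0\pmod p,\\
1&\text{otherwise.}
\end{cases}
$$
Then $|\psi_p|=1$ everywhere, and $\psi_p=1$ on $A$. By the evaluation of Gauss sums, the Fourier coefficients of $\psi_p$ on $\bZ/p\bZ$ have modulus at most $(\sqrt p+1)/p\le2/\sqrt p$. Hence, for distinct good primes $p$ and $p'$, the Chinese remainder theorem gives
\begin{equation}\label{gauss}
\psi_p(m)\overline{\psi_{p'}(m)}=\sum_{b\bmod pp'}\gamma_b\,e\Big(\frac{bm}{pp'}\Big),\qquad|\gamma_b|\le\frac4{\sqrt{pp'}} .
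\end{equation}

Let $f$ have frequencies in $A$, with $\|f\|_2=1$. Note that $|f|^2\le N$. Let $\lambda>0$ satisfy $32y\le\lambda^2\le N$, and let $\eta$ be the measure of the set $U\subset\bR/\bZ$ where $|f|>\lambda$. We claim that
\begin{equation}\label{weak}
\lambda^4\eta\ll_c(\log N)^2 .
\end{equation}

We may suppose that $\eta>0$. Let $v_0$ be equal to $f/|f|$ on $U$ and to zero elsewhere. Let $\Phi\ge0$ be the Fej\'er kernel with $\widehat\Phi(m)=\max(0,1-|m|/(2N))$, and put
$$
v=v_0*\Phi,\qquad u=1_U*\Phi .
$$
Then $|v|\le u$, $\widehat u(0)=\eta$ and $\|v\|_2^2\le\|u\|_2^2\le\eta$. Moreover, $\widehat u(m)=0$ for $|m|\ge2N$. Since $\widehat\Phi\ge1/2$ on $[N]$, Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{dual}
\lambda^2\eta^2\le\Big(\int_0^1 f\,\overline{v_0}\Big)^2\le\sum_{n\in A}|\widehat{v_0}(n)|^2\le4\sum_{n\in A}|\widehat v(n)|^2 .
\end{equation}

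Put $x=\lambda^2/32$, so that $y\le x\le N$, and put $R=\pi_t(x)$. In the sums below, $p$ and $p'$ run over the good primes in $(x/2,x]$. We have
\begin{equation}\label{square}
R^2\sum_{n\in A}|\widehat v(n)|^2\le\sum_{m\in\bZ}|\widehat v(m)|^2\Big|\sum_p\psi_p(m)\Big|^2\le R\eta+\sum_{p\ne p'}|S(p,p')|,
\end{equation}
where
$$
S(p,p')=\sum_{m\in\bZ}|\widehat v(m)|^2\,\psi_p(m)\overline{\psi_{p'}(m)} .
$$
For every real $\alpha$,
\begin{align*}
\Big|\sum_m|\widehat v(m)|^2e(m\alpha)\Big|&=\Big|\int_0^1v(\theta+\alpha)\overline{v(\theta)}\,d\theta\Big|\\
&\le\int_0^1u(\theta+\alpha)u(\theta)\,d\theta=\sum_m|\widehat u(m)|^2e(m\alpha).
\end{align*}
We take $\alpha=b/(pp')$ and sum over $b$. By \eqref{gauss},
$$
|S(p,p')|\le4\sqrt{pp'}\sum_{pp'\mid m}|\widehat u(m)|^2 .
$$
An integer $m$ with $0<|m|<2N$ has at most $w=\log(2N)/\log(x/2)$ prime factors greater than $x/2$. Separating the term $m=0$, we get
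$$
\sum_{p\ne p'}|S(p,p')|\le4x\,(R^2\eta^2+w^2\eta).
$$
Together with \eqref{dual} and \eqref{square}, this yields
$$
\lambda^2\le16x+\frac1\eta\Big(\frac4R+\frac{16xw^2}{R^2}\Big).
$$
Here $16x=\lambda^2/2$. Since $R\ge cx/\log x$ and $4\le x\le N$, the expression in parentheses is $O_c((\log N)^2/x)$. This proves \eqref{weak}.

The set where $|f|^2\le32y$ contributes at most $32y$ to $\int|f|^4$. The remaining values of $|f|$ fall into $O(\log N)$ dyadic ranges, and by \eqref{weak} each range contributes $O_c((\log N)^2)$.
\end{proof}

\begin{rem}
Only congruences were used. So the same proof gives $\kappa(A)\ll(\log N)^3$ for any set $A\subset[N]$ that lies, modulo each odd prime, in some translate of the set of squares. On the other hand, if $a=1$ and $q$ is divisible by all the primes up to some huge bound, then every term $qn+a$ is a square modulo each of them. Such progressions are the subject of the next two sections.
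\end{rem}

\section{Five powers in arithmetic progression: the technique}\label{five}

We now show that five powers in a progression restrict the primes dividing its common difference. The tools are those of Faltings' proof of the Mordell conjecture, together with isogeny estimates; compare their use by Alp\"oge \cite{Alpoge}. We need the following known results.

\begin{itemize}
\item[(F1)] Two abelian varieties over a number field $F$ are isogenous over $F$ if the representations of $\Gal(\Qbar/F)$ on their $2$-adic Tate modules have the same character \cite{Faltings}.

\item[(F2)] Fix a projective embedding of the coarse moduli space of principally polarized abelian varieties of a given dimension, and write $\mu(J)$ for the point defined by $J$. There is a constant $C$ such that, for all $J$ over $\Qbar$,
$$
C^{-1}h(\mu(J))-C\le\hF(J)\le C\,h(\mu(J))+C .
$$
See \cite[\S3]{Faltings}, and also \cite{Pazuki}. By Lemma \ref{heights}, the choice of embedding does not matter.

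\item[(MW)] If two abelian varieties $\cA$ and $\cA'$ are isogenous over a number field $F$, then
$$
\hF(\cA')\le\hF(\cA)+C\log(2+|\hF(\cA)|),
$$
where $C$ depends only on $\dim\cA$ and $[F:\bQ]$. This follows from the isogeny estimate of Masser and W\"ustholz \cite{MW}, in the form given by Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GR}.
\end{itemize}

We first set up a Kodaira--Parshin family over $\cC$. Consider the connected Galois covers $Z\to C_I$, with group the symmetric group $S_3$, that are branched at exactly one point $P\in C_I$. They exist for every $(I,P)$, since a $3$-cycle is the commutator of two transpositions. The local monodromy at $P$ is always a $3$-cycle, so $Z$ has genus $6g-3$. As $S_3$ has trivial centre, these covers have a fine moduli scheme $Y$, which is finite and \'etale over $\cC$. (See \cite{BR} for Hurwitz spaces in families, and \cite[\S7]{LV} for this construction on a single curve.) Let $J\to Y$ be the Jacobian of the universal cover $Z$.

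Fix a multiple $M$ of $6k$ such that the following objects extend over $\bZ[1/M]$ with the stated properties: the smooth projective family $\cC\to\cB$ with its action of $\Upsilon$, the finite \'etale cover $Y\to\cC$, and the abelian scheme $J\to Y$. All these data depend only on $k$.

\begin{lemma}\label{family}
Let $I\in[N]^5$ have distinct entries, and let $z\in Y(\Qbar)$ lie above $P\in C_I(\Qbar)$. Then, for a constant $C$ depending only on $k$:
\begin{enumerate}
\item $h(\tau(P))\le C\,\hF(J_z)+C^2\log N$.
\item If $P$ is a trivial point, then $\hF(J_z)\le C\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The morphism $z\mapsto(\mu(J_z),I)$ on $Y$ has finite fibres. Indeed, by Torelli's theorem, $\mu(J_z)$ determines the curve $Z_z$. By de Franchis' theorem, there are only finitely many non-constant maps $Z_z\to C_I$. So there are finitely many possibilities for the branch point $P$, and hence for $z$. By Lemma \ref{heights} and a Segre embedding,
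$$
h(\tau(P))\ll h(\mu(J_z))+\log N .
$$
Now (1) follows from (F2).

The closed subset of $Y$ lying above $\tau=\infty$ is finite over $\cB$. On this subset, Lemma \ref{heights} gives $h(\mu(J_z))\ll\log N$, and (2) follows from (F2).
\end{proof}

Fix $I\in[N]^5$ with distinct entries, and put $\mathcal O=\bZ[1/(M\Delta_I)]$. By properness, any $P\in C_I(\bQ)$ extends to an $\mathcal O$-point of $\cC$. Let $W_P$ be the pullback of $Y\to\cC$ along the orbit map
$$
\Upsilon_{\mathcal O}\longrightarrow\cC,\qquad\sigma\longmapsto\sigma P .
$$
It is finite and \'etale over $\mathcal O$. Pull $J$ back to $W_P$, and let $\cA_P$ be its Weil restriction to $\mathcal O$. This is an abelian scheme over $\mathcal O$, whose relative dimension $D$ depends only on $k$. Over $\Qbar$, it is the product of the Jacobians $J_z$ attached to the points of $W_P(\Qbar)$.

\begin{lemma}\label{compare}
Let $P\in C_I(\bQ)$, and put $F=\bQ(\mu_k)$.
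\begin{enumerate}
\item If $p\nmid M\Delta_I$ and $P\equiv\sigma T\pmod p$ for some $\sigma\in\Upsilon(\bF_p)$, then $\cA_P$ and $\cA_T$ have isomorphic fibres over $\bF_p$.
\item If $\cA_P$ and $\cA_T$ are isogenous over $F$, then $h(\tau(P))\ll\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under the hypothesis of (1), translation by $\sigma$ on $\Upsilon_{\bF_p}$ identifies the fibres of $W_P$ and $W_T$ over $\bF_p$, compatibly with their maps to $Y$. Weil restriction commutes with base change, so (1) follows.

The Faltings height is additive on products. By Lemma \ref{family}(2) and the lower bound in (F2), we have $|\hF(\cA_T)|\ll\log N$. Under the hypothesis of (2), it follows from (MW) that $\hF(\cA_P)\le C\log N$ for some constant $C$. The heights of the factors $J_z$ of $\cA_P$ are bounded below, so each of them is $O(\log N)$. We conclude by applying Lemma \ref{family}(1) to a point $z$ above $P$.
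\end{proof}

\begin{prop}\label{field}
There are constants $d_0$ and $C_0$, depending only on $k$, with the following property. Let $I\in[N]^5$ have distinct entries forming a $t$-admissible set. Then there are a Galois extension $K_I/\bQ$ and a non-empty union of conjugacy classes $\Sigma_I\subset\Gal(K_I/\bQ)$ such that:
\begin{enumerate}
\item $[K_I:\bQ]\le d_0$, and $K_I$ is unramified at the primes not dividing $M\Delta_I$.
\item With at most $C_0\log N$ exceptions, every unramified prime $p$ with $\Frob_p\in\Sigma_I$ is good for $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ be the point \eqref{point}. Suppose first that $\cA_P$ and $\cA_T$ are isogenous over $F$. By Lemma \ref{compare}(2), the denominator of $t$ has $O(\log N)$ prime factors. So we may take $K_I=F$ and $\Sigma_I=\{1\}$.

Suppose now that they are not isogenous over $F$. We use the Faltings--Serre argument. Put $G_\bQ=\Gal(\Qbar/\bQ)$ and $G_F=\Gal(\Qbar/F)$, and let
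$$
\rho=(\rho_P,\rho_T):G_\bQ\longrightarrow \mathrm{GL}_{2D}(\bZ_2)\times \mathrm{GL}_{2D}(\bZ_2)
$$
be the action on the two $2$-adic Tate modules. It is unramified at the primes not dividing $M\Delta_I$. Let $\cM$ be the $\bZ_2$-span of $\rho(G_F)$. This is a ring, and it is a free $\bZ_2$-module of rank at most $8D^2$.

Let $K_I$ be the field fixed by the kernel of $G_F\to(\cM/2\cM)^*$. Conjugation by $\rho(G_\bQ)$ preserves $\cM$, so $K_I$ is Galois over $\bQ$. It contains $F$, and it satisfies (1) with $d_0=k\,2^{8D^2}$.

The difference of the two traces is a linear form $\ell:\cM\to\bZ_2$. By (F1), it is not zero, so $\ell(\cM)=2^e\bZ_2$ for some $e\ge0$. The function
$$
\gamma\longmapsto2^{-e}\ell(\rho(\gamma))\bmod 2
$$
on $G_F$ factors through $\Gal(K_I/F)$, and it is invariant under conjugation by $G_\bQ$. It is not identically zero, because $\rho(G_F)$ spans $\cM$. Let $\Sigma_I\subset\Gal(K_I/F)$ be its support.

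Let $p\nmid M\Delta_I$ satisfy $\Frob_p\in\Sigma_I$. Then $p$ splits completely in $F$, so $p\equiv1\pmod k$. Moreover,
$$
\tr\rho_P(\Frob_p)\ne\tr\rho_T(\Frob_p),
$$
so the fibres of $\cA_P$ and $\cA_T$ over $\bF_p$ are not isomorphic. By Lemma \ref{compare}(1) and \eqref{reduction}, the prime $p$ does not divide the denominator of $t$. Thus $p$ is good for $t$. Since $|\Delta_I|\le N^{10}$, only $O(\log N)$ primes divide $M\Delta_I$, and (2) follows.
\end{proof}

Recall that a Galois number field $L$ of degree $d$ satisfies
\begin{equation}\label{disc}
D_L\le\Big(d\prod_{p\mid D_L}p\Big)^{d}
\end{equation}
(see \cite[\S1]{Serre}). In particular, $\log D_{K_I}\ll\log N$.

\section{Many powers in arithmetic progression: the choice of five}\label{many}

To use Proposition \ref{field}, we need the Chebotarev theorem in $K_I$ for primes as small as a power of $\log N$. This is not known for every field, but it is known for almost all of them. We state the theorem of Lemke Oliver and Smith \cite{LOS} in a weakened form, without their explicit constants.

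\begin{thm}[Lemke Oliver and Smith]\label{los}
Let $d\ge2$ and $\nu>0$. There are constants $c_1,C_1>0$ and a set $\cE$ of Galois number fields of degree at most $d$ such that:
\begin{enumerate}
\item For all $X\ge1$, the number of $L\in\cE$ with $D_L\le X$ is at most $C_1X^{\nu}$.
\item If $L\notin\cE$ is Galois over $\bQ$ with $2\le[L:\bQ]\le d$, and $\chi$ is a faithful irreducible character of $\Gal(L/\bQ)$, then
$$
\Big|\sum_{p\le x,\ p\nmid D_L}\chi(\Frob_p)\Big|\le C_1\,x\exp\big(-c_1\sqrt{\log x}\,\big)
$$
for all $x\ge(\log D_L)^{C_1}$.
\end{enumerate}
\end{thm}

An exceptional field can lie in $K_I$ only if its ramified primes divide $M\Delta_I$. This might happen for every choice of $I$ in $A$, for instance if $A$ lies in one residue class. The next lemma removes the difficulty by passing to a subprogression.

\begin{lemma}\label{spread}
Let $\delta>0$, and let $A\subset[N]$ satisfy $\#A\ge N^\delta$. There are integers $0\le r<s$ such that $A'=\{n\ |\ r+sn\in A\}$ has the following properties.
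\begin{enumerate}
\item $\#A'\ge N^{\delta/2}$.
\item For every squarefree $b\ge1$, the number of $I\in(A')^5$ with $\Delta_I\ne0$ and $b\mid\Delta_I$ is $O_\delta\big(b^{-\delta/30}(\#A')^5\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the pairs $0\le r<s\le N$, choose one that maximizes
$$
s^{\delta/2}\,\#\big(A\cap(r+s\bZ)\big).
$$
Comparing with $s=1$ gives (1).

Let $m\ge1$. If $sm\le N$, then by maximality each class modulo $m$ contains at most $m^{-\delta/2}\#A'$ elements of $A'$. If $sm>N$, each class contains at most one. In both cases, the number of ordered pairs of distinct elements of $A'$ that are congruent modulo $m$ is at most $m^{-\delta/2}(\#A')^2$.

If $b\mid\Delta_I$, then one of the ten differences $n_j-n_i$ is divisible by a divisor $m\ge b^{1/10}$ of $b$. So the number of tuples in (2) is at most $10\,b^{-\delta/20}(\#A')^5$ times the number of divisors of $b$. The divisor bound completes the proof.
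\end{proof}

\begin{thm}\label{good}
For every $\delta>0$ there are constants $C_2$ and $N_0$ with the following property. If $N\ge N_0$ and $A\subset[N]$ is $t$-admissible with $\#A\ge N^\delta$, then
$$
\pi_t(x)\ge\frac{x}{4d_0\log x}\qquad\text{for all }x\ge(\log N)^{C_2}.
$$
\end{thm}

\begin{proof}
In this proof, constants may depend on $\delta$. Take $A'$ from Lemma \ref{spread}, and put $t'=(t+r)/s$. By Lemma \ref{sub}, the set $A'$ is $t'$-admissible, and it is enough to bound $\pi_{t'}(x)$ from below.

Apply Theorem \ref{los} with $d=d_0$ and $\nu=\delta/(60d_0)$. For $L\in\cE$, let $b_L$ be the product of the primes that divide $D_L$ but not $M$. By \eqref{disc}, we have $b_L\gg D_L^{1/d_0}$. Let $D_0\ge1$. By Lemma \ref{spread}(2), the proportion of tuples $I\in(A')^5$ that have distinct entries and satisfy $b_L\mid\Delta_I$ for some $L\in\cE$ with $D_L>D_0$ is
$$
\ll\sum_{L\in\cE,\ D_L>D_0}D_L^{-2\nu}\ll D_0^{-\nu}.
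$$
Here we summed over dyadic ranges, using Theorem \ref{los}(1). Fix $D_0$, depending only on $k$ and $\delta$, so that this proportion is at most $1/4$. For large $N$, at least half of all tuples have distinct entries, by Lemma \ref{spread}(1). So there is a tuple $I\in(A')^5$ with distinct entries such that $b_L\nmid\Delta_I$ for all $L\in\cE$ with $D_L>D_0$.

Let $K=K_I$ and $\Sigma=\Sigma_I$ be given by Proposition \ref{field} for $I$ and $t'$. If $L\in\cE$ is a subfield of $K$, then $b_L\mid\Delta_I$, and therefore $D_L\le D_0$.

Put $C_2=C_1+2$ and let $x\ge(\log N)^{C_2}$. Below, $o(\cdot)$ refers to $N\to\infty$ and is uniform in $A$, $t$ and $x$. Note that $\log N=o(x/\log x)$. We claim that every non-trivial irreducible character $\chi$ of $\Gal(K/\bQ)$ satisfies
\begin{equation}\label{cancel}
\sum_{x/2<p\le x,\ p\nmid D_K}\chi(\Frob_p)=o\Big(\frac{x}{\log x}\Big).
\end{equation}
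Let $L\subset K$ be the field fixed by the kernel of $\chi$, so that $\chi$ is a faithful character of $\Gal(L/\bQ)$. Replacing $D_K$ by $D_L$ changes the sum by $O(\log N)$. If $L\notin\cE$, then \eqref{cancel} follows from Theorem \ref{los}(2), because $\log D_L\ll\log N$. If $L\in\cE$, then $L$ belongs to the fixed finite set of fields with $D_L\le D_0$, and \eqref{cancel} follows from the classical Chebotarev theorem.

Now expand the indicator function of $\Sigma$ in irreducible characters. There are at most $d_0$ of them, and every coefficient has modulus at most $1$. The coefficient of the trivial character is at least $1/d_0$. By \eqref{cancel} and the prime number theorem, the number of unramified primes $p\in(x/2,x]$ with $\Frob_p\in\Sigma$ is at least
$$
\Big(\frac1{2d_0}-o(1)\Big)\frac{x}{\log x}.
$$
All but $C_0\log N$ of them are good for $t'$, and the theorem follows.
\end{proof}

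\section{Consequences and comments}\label{consequences}

We can now put the two parts together.

\begin{proof}[Proof of Theorem \ref{main}]
Since $\kappa(\cS)\le N$, we may suppose that $N$ is large. Put $t=a/q$ and $A=\cS\setminus\{-t\}$. The set $A$ is $t$-admissible, and by \eqref{trivial} it is enough to bound $\kappa(A)$.

If $\#\cS\ge N^\eps$, then $\#A\ge N^{\eps/2}$. By Theorem \ref{good}, we may apply Proposition \ref{fourth} with $c=1/(4d_0)$ and $y=(\log N)^{C_2}$. This proves (D). If $\#\cS<N^\eps$, then $\kappa(\cS)<N^\eps$ by \eqref{trivial}. So (U) holds in both cases.

For (R), we may suppose that $\#A\ge5$. Choose any five elements of $A$, and let $K$ and $\Sigma$ be given by Proposition \ref{field}. Under the Riemann hypothesis for $K$, the number of unramified primes $p\le x$ with $\Frob_p\in\Sigma$ is
$$
\frac{\#\Sigma}{[K:\bQ]}\,\mathrm{Li}(x)+O\big(\sqrt x\,(\log D_K+[K:\bQ]\log x)\big).
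$$
This is the theorem of Lagarias and Odlyzko, in the form of \cite[Th\'eor\`eme 4]{Serre}. Since $\log D_K\ll\log N$, we obtain $\pi_t(x)\ge x/(4d_0\log x)$ for all $x\ge(\log N)^3$. Now (R) follows from Proposition \ref{fourth}.
\end{proof}

The first application concerns the conjectures of Chang and Ruzsa. It places no restriction on the size of the elements of the set.

\begin{cor}\label{chang}
Let $\beta\ge1$. Let $X$ be a set of $m\ge3$ perfect $k$-th powers contained in an arithmetic progression of integers of length at most $m^\beta$. Then
$$
E(X)\le Cm^2(\log m)^{C}\qquad\text{and}\qquad\#(X+X)\ge\frac{m^2}{C(\log m)^{C}},
$$
where $C$ depends only on $k$ and $\beta$.
\end{cor}

\begin{proof}
The set $X$ is an affine image of a subset of some $\cS_N^k(q,a)$ with $N\le m^\beta$. Apply (D) with $\eps=1/\beta$, and then \eqref{energy}.
\end{proof}

Under the hypothesis of (R), the same argument gives $E(X)\le m^{2+o(1)}$ even when the progression has length $\exp(m^{o(1)})$.

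The second application bounds the number of powers at an arbitrary set of positions.

\begin{cor}\label{patterns}
Let $B\subset[N]$ and $\eps>0$. For all integers $q\neq0$ and $a$,
$$
\#\{n\in B\ |\ qn+a\text{ is a $k$-th power}\}\ll_{k,\eps}N^{\eps}\,\#(B+B)^{1/2}.
$$
\end{cor}

\begin{proof}
Put $A=B\cap\cS_N^k(q,a)$. By \eqref{energy}, we have $(\#A)^2\le\kappa(A)\,\#(B+B)$. Now apply (U).
\end{proof}

\begin{exmp}
The choice $B=[N]$ gives $Q(N)\le N^{1/2+o(1)}$. More generally, if $B\subset[N]$ is a generalized arithmetic progression of rank $r$ and volume $V$, the bound is $O(N^\eps2^{r/2}\sqrt V)$.

The corollary also applies to sets that are too sparse for any bound on $Q(N)$ to be of use. Let $B$ be the set of the $2^d$ integers in $[10^d]$ whose decimal digits are all $0$ or $1$. Then $\#B$ is smaller than the square root of the length $10^d$. Since $\#(B+B)=3^d$, at most $3^{d/2+o(d)}$ of the numbers $qn+a$ with $n\in B$ are squares, uniformly in $q$ and $a$.
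\end{exmp}

\begin{rem}
By H\"older's inequality, every $f$ with frequencies in $A$ satisfies $\|f\|_2\le\kappa(A)^{1/2}\|f\|_1$. So (U) shows that all the norms $\|f\|_p$ with $1\le p\le4$ agree up to a factor $N^{o(1)}$ when the frequencies of $f$ lie in $\cS^k_N(q,a)$.
\end{rem}

\begin{rem}
The method depends on the fact that an arithmetic progression has a single uncontrolled parameter $t$. This is why we meet curves, with bad reduction only at the primes dividing $M\Delta_I$. A general set of squares with large energy, such as a Hilbert cube with unrelated generators, leads instead to a variety of higher dimension. We have no substitute for Proposition \ref{field} on such a variety, and so our argument does not reach Chang's conjecture for arbitrary sets of squares.
\end{rem}

\end{document}
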